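\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\tH}{\widetilde{\mathcal H}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Mollified ball multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge2$, and for $\frac{2d}{d+1}<p<\frac{2d}{d-1}$, the ball multiplier mollified at scale $\delta$ has $L^p$ norm $O\big((\log\frac1\delta\,\log\log\frac1\delta)^{d|1/p-1/2|}\big)$. The factor $d$ in the exponent cannot be lowered below $d-1$. The proof rests on a sharp weighted inequality for the ball multiplier itself.
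\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$ and $\widehat f(\xi)=\int_{\R^d}f(x)e^{-i\inn x\xi}dx$. We write $m(D)$ for the operator with Fourier multiplier $m$, and $\|m\|_{M_p}=\|m\|_{M_{p'}}$ for its norm on $L^p(\R^d)$.

Let $S$ be the operator whose multiplier is the indicator of the unit ball. By Fefferman's theorem \cite{Fe}, $S$ is unbounded on $L^p$ when $p\neq2$. One measures the failure by smoothing the multiplier and asking how fast the norm grows as the smoothing is removed. Following Carbery and Seeger \cite{CS}, we take a bounded function $\eta$ supported in $[-\frac12,\frac12]$ with integral one, and consider
\[
h_\delta(\xi)=\int \one_{\{|\xi|\le 1+\delta u\}}\,\eta(u)\,du,
\qquad
m_\alpha(\xi)=(1-|\xi|^2)_+^\alpha
\]
as $\delta,\alpha\to0$. We are concerned with the range in which no power of $1/\delta$ is lost, so we assume throughout that
\[
\sigma:=\Big|\frac1p-\frac12\Big|\le\frac1{2d},
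\qquad\text{that is,}\qquad \frac{2d}{d+1}\le p\le\frac{2d}{d-1}.
\]

Put $N=\log\frac1\delta$. In the plane, logarithmic bounds go back to C\'ordoba \cite{Co}. It is shown in \cite{CS} that
\[
N^{\sigma}\lesssim\|h_\delta\|_{M_p(\R^2)}\lesssim N^{4\sigma},
\]
and that the upper bound is attained at $p=4$. The exponent $4\sigma$ also occurs in the estimate for regular polygons in \cite{ADHPR}.

For $d\ge3$, any bound by a power of $N$ in the whole range implies the Bochner--Riesz conjecture. That conjecture is a consequence of the recent proof of the local smoothing conjecture by OpenAI \cite{OA}, in which the loss at the critical exponent is logarithmic; see \cite[\S1.3.3]{LR}. Sharp bounds for the resolvent, under a logarithmic form of local smoothing, are in \cite{HS}. However, $\|h_\delta\|_{M_p}\gtrsim N$ at the endpoints in every dimension \cite[\S2]{CS}. Interpolating an endpoint bound with $L^2$ can therefore give nothing better than $N^{2d\sigma}$.

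We halve this exponent. To state the result uniformly in $p$, define for $N\ge3$
\begin{gather*}
\Theta=\Theta_p(N)=\min\{N,(1-2d\sigma)^{-1}\},\\
\lambda_p(N)=N^{(d-1)\sigma}\,\Theta^{\frac12+\sigma},
\qquad
\Lambda_p(N)=\big(N(\Theta+\log N)\big)^{d\sigma}.
\end{gather*}

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $d$ and $\eta$, such that for $N=\log\frac1\delta\ge3$ and $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$,
\[
C^{-1}\lambda_p(N)\le\|h_\delta\|_{M_p(\R^d)}\le C\Lambda_p(N).
\]
In particular, for fixed $p$ with $\frac{2d}{d+1}<p<\frac{2d}{d-1}$,
\begin{equation}\label{eq:interior}
\big(\log\tfrac1\delta\big)^{(d-1)|\frac1p-\frac12|}
\lesssim\|h_\delta\|_{M_p(\R^d)}\lesssim_p
\big(\log\tfrac1\delta\,\log\log\tfrac1\delta\big)^{d|\frac1p-\frac12|}.
\end{equation}
\end{thm}

Thus the norm is $o(N^{1/2})$ at every interior $p$, and no smaller power of $N$ works for all $d$ and all interior $p$. Within distance $O(1/N)$ of the endpoints both bounds are of order $N$, so the growth exponent jumps at the endpoints in every dimension. We do not determine the exact exponent in the interior: the two exponents in \eqref{eq:interior} differ by $\sigma<\frac1{2d}$.

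The upper bound comes from a weighted inequality in which no mollification appears. Let $B_R=\{x\in\R^d:|x|<R\}$.

\begin{thm}\label{thm:weight}
There is a constant $C=C(d)$ with the following property. For each nonnegative $V\in C_c(\R^d)$, $V\not\equiv0$, there is a bounded continuous function $W>0$ such that
\begin{equation}\label{eq:Wsize}
\|W\|_{L^d(B_R)}\le C\log R\,\|V\|_d\qquad\text{for all }R\ge2,
\end{equation}
and such that, for all $f\in L^2(\R^d)$ and $0<\eps\le\frac12$,
\begin{equation}\label{eq:weight}
\int|Sf|^2\,V\,W^{-\eps}\,dx\le\frac C\eps\int|f|^2\,W^{1-\eps}\,dx .
\end{equation}
\end{thm}

The weight $W$ is obtained from a quaternionic Monge--Amp\`ere equation. The idea of using this equation, together with filtered waves in an enlarged space and a superharmonic function of time and two auxiliary variables, is due to \cite{OA}. We know that work only through the account in \cite{LR}, and use none of its results. Lemma~\ref{lem:identity} below is a Schr\"odinger counterpart of the positive divergence-free tensor described there.

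Our argument solves a single stationary equation, with right-hand side determined by $V$. The main step is to add up all the dyadic annuli near the sphere at the cost $1/\eps$, however many there are. For this we use that the Schr\"odinger evolution of $Sf$, suitably modulated, is bounded and holomorphic in a half-plane of complex times. We combine this with the strict concavity of $w\mapsto w^{1-\eps}$, in the manner of Uchiyama's lemma (see \cite{PTW}).

\begin{rem}
Stein \cite{St} proposed to control $S$ on weighted $L^2$ spaces by a Kakeya-type maximal function of the weight. The corresponding conjecture for the extension operator is false \cite{Ca,CGKOZZ}. Theorem~\ref{thm:weight} gives control by a different majorant, which has the logarithmic $L^d$ bound expected of such a maximal function. The model case, $V$ a bump function and $W\approx(1+|x|)^{-1}$, is of the type treated by Hirschman \cite{Hi}.
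\end{rem}

\begin{cor}\label{cor:appl}
Let $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$.

(i) For $0<\alpha\le\frac13$ we have $\lambda_p(1/\alpha)\lesssim\|m_\alpha\|_{M_p}\lesssim\Lambda_p(1/\alpha)$.

(ii) Let $\gamma_\beta(\xi)=\big(\log\frac{e}{1-|\xi|^2}\big)^{-\beta}$ for $|\xi|<1$, and $\gamma_\beta(\xi)=0$ otherwise. Then $\gamma_\beta\in M_p$ if $\beta>d\sigma$ and $\sigma<\frac1{2d}$, and also if $\beta>1$ and $\sigma=\frac1{2d}$.

(iii) For $\log R\ge3$, the partial sum operator $f\mapsto\sum_{|n|\le R}\widehat f(n)e^{i\inn nx}$ has norm $O(\Lambda_p(\log R))$ on $L^p(\mathbb T^d)$.
\end{cor}

\subsubsection*{Notation}
The constants implicit in $\lesssim$ and $\approx$ may depend on $d$, $\eta$ and $\beta$. Any other dependence is shown by a subscript. We write $\jb X=(1+|X|^2)^{1/2}$. Inner products are linear in the first entry, and inequalities between Hermitian matrices refer to quadratic forms.

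\section{Lower bounds}\label{sec:lower}

We combine two known obstructions: Besicovitch compression of the input \cite{Fe,Ke}, and the slow decay of the kernel, which underlies the radial examples in \cite{KT,CS}. The Besicovitch sets are products of Keich's planar sets. For Kakeya sets of this size in $\R^d$ see \cite{FS}.

\begin{lem}\label{lem:lower}
Let $\log R\ge3$ and $0\le\alpha\le1/\log R$. Let $m$ be continuous and compactly supported, with $m(0)=1$. Suppose that its kernel satisfies
\begin{equation}\label{eq:asym}
K(x)=|x|^{-\frac{d+1}2-\alpha}\big(A\cos(|x|-\theta)+O(|x|^{-1})\big),\qquad 1\le|x|\le R,
\end{equation}
with $A\approx1$ and $\theta\in\R$. Then $\|m\|_{M_p}\gtrsim\lambda_p(\log R)$.
\end{lem}

\begin{proof}
By duality we may take $p\le2$. Since $\|m\|_{M_p}\ge1$ we may assume that $R$ is large. Let $n=\lfloor\frac14\log_2R\rfloor$ and $r=2^n$. For $\omega\in\{0,1\}^n$ put
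\[
\ell_\omega(t)=\sum_{k=1}^n\omega_k2^{-k}\Big(t-\frac kn\Big).
\]

Let $0\le t\le\frac12$ and $k_0=\lfloor nt\rfloor$. The terms with $k>k_0$ have total size at most $2^{1-k_0}/n$, and there are $2^{k_0}$ choices for the remaining terms. Hence
\begin{equation}\label{eq:compress}
\Big|\bigcup_\omega\,[\ell_\omega(t)-2^{-n},\ell_\omega(t)+2^{-n}]\Big|\lesssim \frac1n+2^{k_0-n}\lesssim\frac1n .
\end{equation}
If instead $t\ge2$, and $k$ is the first index at which $\omega$ and $\omega'$ differ, then
\begin{equation}\label{eq:separate}
|\ell_\omega(t)-\ell_{\omega'}(t)|\ge\Big(t-\frac kn\Big)\Big(2^{-k}-\sum_{k<j\le n}2^{-j}\Big)\ge t\,2^{-n-1}.
\end{equation}

For each of the $r^{d-1}$ tuples $\nu=(\omega^1,\dots,\omega^{d-1})$, let $\ell_\nu=(\ell_{\omega^1},\dots,\ell_{\omega^{d-1}})$. Let $e_\nu$ be the unit direction of the line $t\mapsto r^2(t,\ell_\nu(t))$, and let $x_\nu$ be its point with $t=\frac14$. Let $T_\nu$ be the cylinder about this line with center $x_\nu$, length $cr^2$ and radius $cr$, where $c$ is a small constant. By \eqref{eq:compress}, the union $G$ of the $T_\nu$ has measure $O(n^{1-d}r^{2d})$. For $g_\nu(x)=e^{i\inn x{e_\nu}}\one_{T_\nu}(x)$, H\"older's inequality gives
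\begin{equation}\label{eq:input}
\Big\|\Big(\sum_\nu|g_\nu|^2\Big)^{1/2}\Big\|_p\le|G|^{\sigma}\Big(\sum_\nu|T_\nu|\Big)^{1/2}\lesssim n^{-(d-1)\sigma}r^{2d/p}.
\end{equation}

By \eqref{eq:separate} the sets
\[
E_\nu=\{r^2(t,x'):\ 2\le t\le r,\ |x'-\ell_\nu(t)|<t\,2^{-n-2}\}
\]
are disjoint. Let $x=r^2(t,x')\in E_\nu$ and $y\in T_\nu$. The vector $\frac{x-y}{|x-y|}-e_\nu$ has length $O(r^{-1})$, and its component along $e_\nu$ is $O(r^{-2})$. Integrating the gradient of $y\mapsto|x-y|$ along the segment from $x_\nu$ to $y$, we get
\[
|x-y|=|x-x_\nu|-\inn{y-x_\nu}{e_\nu}+O(c).
\]
Also $|x-y|=(1+O(c))|x-x_\nu|\approx tr^2$. Insert this in \eqref{eq:asym}. For an interval $I$ and a real number $\varphi$, we have $\int_Ie^{iu}\cos(\varphi-u)\,du=\frac12e^{i\varphi}|I|+O(1)$. So, if $c$ is small and $r$ is large,
\[
|K*g_\nu(x)|\gtrsim|T_\nu|\,(tr^2)^{-\frac{d+1}2}\gtrsim t^{-\frac{d+1}2}.
\]
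Since $d-p\frac{d+1}2=-\frac p2(1-2d\sigma)$, it follows that
\begin{equation}\label{eq:output}
\Big\|\Big(\sum_\nu|K*g_\nu|^2\Big)^{1/2}\Big\|_p^p\gtrsim r^{2d}\int_2^r t^{-\frac p2(1-2d\sigma)}\frac{dt}t\approx r^{2d}\,\Theta_p(\log R).
\end{equation}
By the Marcinkiewicz--Zygmund theorem, the norm of $m(D)$ on $L^p(\ell^2)$ is $\|m\|_{M_p}$. Comparing \eqref{eq:input} and \eqref{eq:output} proves the lemma.
\end{proof}

The kernel of $m_\alpha$ is a multiple of $|x|^{-d/2-\alpha}J_{d/2+\alpha}(|x|)$. It satisfies \eqref{eq:asym} for all $|x|\ge1$, uniformly in $0\le\alpha\le\frac13$ \cite[Ch.~IV]{SW}. Taking $R=e^{1/\alpha}$ gives the lower bound in Corollary~\ref{cor:appl}(i).

If $K_0$ is the kernel of $S$, then the kernel of $h_\delta$ is
\[
\int(1+\delta u)^dK_0((1+\delta u)x)\,\eta(u)\,du .
\]
It satisfies \eqref{eq:asym} with $\alpha=0$ and $R=\delta^{-1/2}$, because $\delta|x|\le|x|^{-1}$ for $|x|\le R$. This gives the lower bound in Theorem~\ref{thm:main} for $N\ge6$. For smaller $N$ that bound is trivial.

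\section{Upper bounds}\label{sec:upper}

\subsection{Consequences of Theorem~\ref{thm:weight}}\label{sec:appl}

Let $\Gamma_p(R)$ be the norm of the operator $f\mapsto\one_{B_R}S(\one_{B_R}f)$ on $L^p$. We first show that
\begin{equation}\label{eq:local}
\Gamma_p(R)\lesssim\Lambda_p(N),\qquad N=\log R\ge3 .
\end{equation}
By duality let $p\ge2$, and put $\eps=1-2d\sigma$.

Suppose first that $0<\eps\le\frac12$. Let $f\in L^p$ be supported in $B_R$, and suppose that $g\in C_c(B_R)$ satisfies $0\le g\le|Sf|$ and $\|g\|_p=1$. Apply Theorem~\ref{thm:weight} to $V=g^{p/d}$. Then $V^d\,dx$ is a probability measure and $g^2V=V^{d+\eps}$. Jensen's inequality, \eqref{eq:weight} and H\"older's inequality give
\[
\|W\|_{L^d(B_R)}^{-\eps}\le\int\Big(\frac VW\Big)^{\eps}V^d
\le\int|Sf|^2VW^{-\eps}
\le\frac C\eps\|f\|_p^2\,\|W\|_{L^d(B_R)}^{1-\eps}.
\]
By \eqref{eq:Wsize}, $1\lesssim\eps^{-1}N\|f\|_p^2$. Since $Sf$ is continuous, homogeneity yields
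\begin{equation}\label{eq:sqrt}
\Gamma_p(R)\lesssim(N/\eps)^{1/2},\qquad 0<\eps\le\tfrac12 .
\end{equation}

If $0\le\eps<1/N$, interpolate the case $\eps=1/N$ of \eqref{eq:sqrt} with the trivial bound $\Gamma_\infty(R)\lesssim R^d$. The latter enters with exponent $O(1/N)$, so $\Gamma_p(R)\lesssim N$. Thus
\[
\Gamma_p(R)\lesssim(N\Theta)^{1/2}=(N\Theta)^{d\sigma+\eps/2},\qquad 0\le\eps\le\tfrac12.
\]
This proves \eqref{eq:local} when $\eps\le\eps_1:=1/(2\log N)$. If $\eps>\eps_1$, interpolate the case $\eps=\eps_1$ of \eqref{eq:sqrt} with $\Gamma_2(R)\le1$ to get
\[
\Gamma_p(R)\lesssim(N\log N)^{d\sigma/(1-\eps_1)}\lesssim(N\log N)^{d\sigma}.
\]
So \eqref{eq:local} holds in all cases.

\begin{prop}\label{prop:BV}
Let $N\ge3$. Let $\mu$ be a Lipschitz function on $[0,\infty)$ which vanishes on $[2,\infty)$, with $\|\mu'\|_1\le1$ and $\|\mu'\|_\infty\le e^N$. Then $m(\xi)=\mu(|\xi|)$ satisfies $\|m\|_{M_p}\lesssim\Lambda_p(N)$.
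\end{prop}

\begin{proof}
Let $R=e^{2N}$. We have $m(\xi)=-\int_0^2\one_{\{|\xi|\le\rho\}}\mu'(\rho)\,d\rho$. By scaling, the compression of $m(D)$ to any ball of radius $R$ has norm at most $\Gamma_p(2R)$ on $L^p$.

Take a real even $\phi\in C_c^\infty(B_1)$ with $\|\phi\|_2=1$. Put $\Phi=\phi*\phi$ and $\phi_y=\phi((\cdot-y)/R)$, and let $K$ be the kernel of $m$. Convolution with $K\,\Phi(\cdot/R)$ is the operator
\[
f\mapsto R^{-d}\int\phi_y\,m(D)(\phi_yf)\,dy .
\]
By H\"older's inequality in $y$, its norm is $O(\Gamma_p(2R))=O(\Lambda_p(N))$.

The rest of $K$ is the sum, over $\rho=2^jR$ with $j\ge0$, of the kernels
\[
K_\rho(x)=K(x)\big(\Phi(x/2\rho)-\Phi(x/\rho)\big).
\]
Here $\widehat{K_\rho}$ is the convolution of $m$ with $\rho^d\Upsilon(\rho\,\cdot)$, for a fixed Schwartz function $\Upsilon$ of integral zero. Hence $\|\widehat{K_\rho}\|_\infty+\|\widehat{K_\rho}\|_2\lesssim e^N\rho^{-1}$, and by the Cauchy--Schwarz inequality $\|K_\rho\|_1\lesssim e^N\rho^{d/2-1}$. Interpolation gives
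\[
\|\widehat{K_\rho}\|_{M_p}\lesssim e^N\rho^{d\sigma-1}\le2^{-j/2},
\]
which is summable.
\end{proof}

The proposition applies to a constant multiple of $h_\delta$, and this gives the upper bound in Theorem~\ref{thm:main}.

For Corollary~\ref{cor:appl}(i), write
\[
m_\alpha=\sum_{k\ge0}\big(\min\{m_\alpha,2^{-k}\}-\min\{m_\alpha,2^{-k-1}\}\big).
\]
The profile of the $k$th term has variation at most $2^{-k}$ and derivative at most $2^{-k}2^{(k+1)/\alpha}$ in modulus. Since $\Lambda_p(aN)\le a\Lambda_p(N)$ for $a\ge1$, its norm is $O(2^{-k}(k+1)\Lambda_p(1/\alpha))$, and we sum in $k$.

For (ii), cut $\gamma_\beta$ in the same way at the heights $2^{-k\beta}$. This gives the bound $\sum_k2^{-k\beta}\Lambda_p(2^{k+2})$, which is finite in the stated cases.

For (iii), note that $|n|^2$ is an integer for $n\in\mathbb Z^d$. So $\one_{\{|n|\le R\}}=\mu(|n|/R)$ for a monotone piecewise linear $\mu$ with slope $O(R^2)$. Now use Proposition~\ref{prop:BV} and transference \cite[Ch.~VII, Theorem 3.8]{SW}.

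\subsection{Proof of Theorem~\ref{thm:weight}}

We work on $\R^{3d}$, with variables $X=(x,y)$, where $y=(y',y'')\in\R^d\times\R^d$. For $1\le j\le d$ let
\[
\cD_j=\begin{pmatrix}\partial_{y''_j}&\partial_{x_j}-i\partial_{y'_j}\\ \partial_{x_j}+i\partial_{y'_j}&-\partial_{y''_j}\end{pmatrix}.
\]
For a function $a$, let $\cD a$ be the $2\times2d$ matrix $(\cD_1a,\dots,\cD_da)$, and let $\cH a$ be the $2d\times2d$ matrix with blocks $\cD_j\cD_ka$. The $j$th diagonal block of $\cH a$ is $(\partial_{x_j}^2+\partial_{y_j'}^2+\partial_{y_j''}^2)a$ times the identity. If $a$ is real then $\cH a$ is Hermitian, and
\begin{equation}\label{eq:chain}
\cH(\chi(a))=\chi'(a)\,\cH a+\chi''(a)\,(\cD a)^*\cD a .
\end{equation}

By a \emph{rotation} we mean a rotation of all the planes $(y_j',y_j'')$ through a common angle. A rotation conjugates all the $\cD_j$ by one unitary matrix, so it preserves the condition $\cH a\le0$.

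\subsubsection{The potential}

Adjoin variables $\theta\in\R^d$, and let $\tH a$ be the matrix with blocks $(\partial_{\theta_j}-i\cD_j)(\partial_{\theta_k}+i\cD_k)a$. When quaternions are represented by complex $2\times2$ matrices, this is the quaternionic Hessian on $\R^{4d}=\mathbb H^d$. It equals $\cH a$ if $a$ does not depend on $\theta$. It is nonnegative at any point where the real Hessian is, and $\tH(\chi(a))\ge\chi'(a)\tH a$ for convex $\chi$.

The eigenvalues of such a matrix occur in equal pairs. Taking one from each pair, we obtain $d$ real numbers whose sum is $\Delta a$. Their product is the Moore determinant, denoted by $\Det$. We use three results of Alesker. The first two are in \cite{Al1}, and the third is in \cite{Al2}; see also \cite{Zh}.

\begin{itemize}
\item[(A)] $\Det$ is a homogeneous polynomial of degree $d$ on quaternionic Hermitian matrices. Its polarization $\Det(M_1,\dots,M_d)$ is nonnegative when all $M_j\ge0$.
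\item[(B)] If $a_0,\dots,a_d$ are smooth real functions on an open subset of $\R^{4d}$, and one of them has compact support, then $\int a_0\Det(\tH a_1,\dots,\tH a_d)$ is symmetric in $a_0,\dots,a_d$.
\item[(C)] Let $\Omega\subset\R^{4d}$ be a ball and let $F\in C^\infty(\overline\Omega)$ be strictly positive. Then there is $w\in C^\infty(\overline\Omega)$ with $\tH w\le0$, $\Det(-\tH w)=F$, and $w=0$ on $\partial\Omega$.
\end{itemize}

\begin{lem}\label{lem:potential}
Let $V\in C_c(\R^d)$, $V\ge0$, $\|V\|_d=1$. There is a smooth rotation invariant function $w$ on $\R^{3d}$ such that
\begin{itemize}
\item[(i)] $\cH w\le0$ everywhere, and $-\Delta w(x,y)\ge V(x)$ for $|y|\le1$;
\item[(ii)] $\int_{|X|\le R}w^d\jb y^{-2d-2}dX\lesssim(\log R)^d$ for all $R\ge2$;
\item[(iii)] $w\ge\jb X^{-1}$, and $|\partial^\gamma w|\lesssim_{V,\gamma}\jb X^{-1}$ for every multiindex $\gamma$.
\end{itemize}
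\end{lem}

\begin{proof}
Let $v_0=\jb X^{-1}$. We have $\cH|X|^2=6I$. By \eqref{eq:chain}, the $d$ eigenvalues of $-\cH v_0$ are $3\jb X^{-5}$, once, and $3\jb X^{-3}$, repeated $d-1$ times. Thus $F_0=\Det(-\cH v_0)$ is positive and integrable on $\R^{3d}$.

Choose $F_1\in C_c^\infty(\R^{3d})$ with $F_1\ge V(x)^d\one_{\{|y|\le1\}}$ and $\int F_1\lesssim1$. Let $F=F_0+F_1$, regarded also as a function on $\R^{4d}$ independent of $\theta$. Let $w_L$ be the solution given by (C) on the ball $\Omega_L$ of radius $L$ about the origin. By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
-\Delta w_L\ge dF^{1/d}.
\end{equation}
In particular $w_L\ge0$.

Choose $C_V$ with $F<C_V^dF_0$. At an interior maximum of $w_L-C_Vv_0$ we would have $-\tH w_L\ge-C_V\cH v_0$, and hence $F\ge C_V^dF_0$. So the maximum is on the boundary, and
\begin{equation}\label{eq:barrier}
0\le w_L\le C_Vv_0 .
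\end{equation}

Next we construct a test function. Fix $R\ge100$. For a function of $y$ alone, $\cH$ is unitarily equivalent to the direct sum of four times the complex Hessian in $y'+iy''$ and its conjugate. Hence
\[
\cH\log\jb y>0,\qquad\Det(\cH\log\jb y)=2^d\jb y^{-2d-2}.
\]
Consider the function equal to $\min\{4\log R-\log\jb y,\,R^2v_0\}$ for $|X|\le R^3$, and to $R^2v_0$ elsewhere. The minimum is given by its first entry for $|X|\le2R$, and by its second for $R^2\le|X|\le R^3$. Taking minima preserves the condition $\cH\le0$ in the sense of distributions. Mollifying at a small scale, we obtain a smooth function $v$ on $\R^{3d}$ with
\[
0\le v\le4\log R,\qquad\cH v\le0,\qquad\Det(-\cH v)\ge\jb y^{-2d-2}\ \text{ for }|X|\le R.
\]

We now use B\l ocki's integration by parts \cite{Bl}. Let
\[
J_k=\int_{\Omega_L}w_L^k\,\Det(-\cH v,\dots,-\cH v,-\tH w_L,\dots,-\tH w_L),
\]
where $-\cH v$ occurs $k$ times. For $1\le k\le d$, let $\chi$ be smooth and convex on $[0,\infty)$, zero near $0$, with $\chi'(t)\le kt^{k-1}$. Then $\chi(w_L)$ has compact support in $\Omega_L$. Writing dots for the last $d-1$ entries in $J_k$, we get from (B) and (A)
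\begin{align*}
\int\chi(w_L)\Det(-\cH v,\dots)&=\int v\,\Det(-\tH(\chi(w_L)),\dots)\\
&\le\int v\,\chi'(w_L)\Det(-\tH w_L,\dots)\le4k(\log R)\,J_{k-1}.
\end{align*}
Letting $\chi(t)$ increase to $t^k$ gives $J_k\le4k(\log R)J_{k-1}$. Since $J_0=\int_{\Omega_L}F\lesssim L^d$, we conclude that
\begin{equation}\label{eq:blocki}
L^{-d}\int_{\Omega_L\cap\{|X|\le R\}}w_L^d\,\jb y^{-2d-2}\,d\theta\,dX\lesssim(\log R)^d .
\end{equation}

Finally we remove $\theta$. Take $\vartheta\in C_c^\infty(B_{1/2})$, nonnegative with integral one. For $|X|<L/2$ put
\[
\overline w_L(X)=L^{-d}\int w_L(\theta,X)\vartheta(\theta/L)\,d\theta,
\]
and put $\overline w_L=0$ elsewhere. By \eqref{eq:barrier}, along a sequence $L\to\infty$ these functions converge weak* in $L^\infty$ to a function $\overline w$ with $0\le\overline w\le C_Vv_0$.

Test \eqref{eq:amgm} and $\tH w_L\le0$ against $\varphi(X)L^{-d}\vartheta(\theta/L)$, where $0\le\varphi\in C_c^\infty$, and move the derivatives to the test function. Terms containing a $\theta$-derivative tend to zero. Hence $\cH\overline w\le0$ and $-\Delta\overline w\ge dF^{1/d}$ as distributions. By \eqref{eq:blocki}, Jensen's inequality and weak lower semicontinuity, $\overline w$ satisfies (ii).

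Mollify $\overline w$ at a scale less than one. Since $F$ is continuous and positive and $d\ge2$, the result satisfies (i) if the scale is small enough. It also satisfies (ii) and the upper bounds in (iii). These properties survive averaging over rotations and adding $v_0$, and this produces $w$.
\end{proof}

\subsubsection{An identity for Schr\"odinger waves}

Let $\fB$ be the space of $f\in L^2(\R^d)$ with $\widehat f$ supported in $\{|\xi|\le2\}$. Let $z=(t,\tau)\in\R\times\R^2$ with $s=|\tau|>0$, and write $\tau\xi=(\tau_1\xi,\tau_2\xi)\in\R^{2d}$. Define
\[
U_zf(X)=(2\pi)^{-d}(\pi s)^{-d/2}\int e^{i\inn x\xi-it|\xi|^2/2}\,e^{-|y-\tau\xi|^2/2s}\,\widehat f(\xi)\,d\xi .
\]
This is an isometry from $\fB$ into $L^2(\R^{3d})$, and it depends smoothly on $z$. For bounded $a$, let $Q_z(a)$ be the operator on $\fB$ given by
\[
\inn{Q_z(a)f}{g}=\int a\,U_zf\,\overline{U_zg}\,dX .
\]
Write $U_s=U_{(0,s,0)}$. Let $\Psi_sf$ be the $\mathbb C^{2d}$-valued function whose $k$th pair of components is
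\[
\Big(-i\partial_{x_k}U_sf-\tfrac12\partial_{y_k'}U_sf,\ \ \tfrac i2\partial_{y_k''}U_sf\Big).
\]
By Plancherel's theorem,
\begin{equation}\label{eq:Psi}
\|\Psi_sf\|_2\lesssim(1+s^{-1/2})\|f\|_2 .
\end{equation}

\begin{lem}\label{lem:identity}
Let $a$ be smooth and bounded, with bounded derivatives, and let $f,g\in\fB$. At $z=(0,s,0)$,
\begin{align}
\inn{\Delta_zQ_z(a)f}{g}&=\int\inn{\cH a\,\Psi_sf}{\Psi_sg}\,dX,\label{eq:second}\\
\inn{(\partial_t+i\partial_{\tau_1})Q_z(a)f}{g}&=\int[\cD a\,\Psi_sf]_2\;\overline{U_sg}\,dX,\label{eq:first}
\end{align}
where $[\,\cdot\,]_2$ is the second component of a vector in $\mathbb C^2$.
\end{lem}

\begin{proof}
After integration by parts, each side of either identity is the integral of $a$ against a function in $L^1(\R^{3d})$. So it suffices to take $a(X)=e^{i\inn\Xi X}$, with $\Xi=(\zeta,\zeta',\zeta'')$.

Integration in $x$ pairs the frequency $\xi-\zeta/2$ of $f$ with the frequency $\xi+\zeta/2$ of $g$. Put $y=\tau\xi+b$, with $b=(b',b'')$. The product of the two normalized Gaussians is $(\pi s)^{-d}e^{-|b|^2/s}e^{-s|\zeta|^2/4}$. Therefore
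\begin{equation}\label{eq:E}
\begin{gathered}
\inn{Q_z(a)f}{g}=(2\pi)^{-d}\int E\,\widehat f(\xi-\tfrac\zeta2)\,\overline{\widehat g(\xi+\tfrac\zeta2)}\,d\xi,\\
E=\exp\Big(i\inn{t\zeta+\tau_1\zeta'+\tau_2\zeta''}{\xi}-\tfrac14|\tau||\Xi|^2\Big).
\end{gathered}
\end{equation}
At $z=(0,s,0)$ we have $\nabla_zE=(p_0,p_1,p_2)E$, where
\[
p_0=i\inn\zeta\xi,\qquad p_1=i\inn{\zeta'}\xi-\tfrac14|\Xi|^2,\qquad p_2=i\inn{\zeta''}\xi .
\]
Since $\Delta_\tau|\tau|=1/s$, we also have
\begin{equation}\label{eq:DeltaE}
\Delta_zE=\Big(p_0^2+p_1^2+p_2^2-\frac{|\Xi|^2}{4s}\Big)E .
\end{equation}

We compute the right-hand sides in the same way. We have $\cD_ka=iZ_ka$, with
\[
Z_k=\begin{pmatrix}\zeta_k''&\zeta_k-i\zeta_k'\\ \zeta_k+i\zeta_k'&-\zeta_k''\end{pmatrix}.
\]
Replace $U_sf$ by the $k$th pair of $\Psi_sf$, and $\overline{U_sg}$ by the conjugate of the $j$th pair of $\Psi_sg$. This inserts in the $b$-integral, respectively, the column and the row
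\[
\Big(\xi_k-\frac{\zeta_k}4+\frac{b_k'}{2s},\ -\frac{ib_k''}{2s}\Big)^{T},
\qquad
\Big(\xi_j+\frac{\zeta_j}4+\frac{b_j'}{2s},\ \frac{ib_j''}{2s}\Big).
\]
After $E$ is factored out, the $b$-integral is taken against the complex measure of total mass one proportional to $\exp(i\inn{\zeta'}{b'}+i\inn{\zeta''}{b''}-|b|^2/s)\,db$. This measure has mean $\frac{is}2(\zeta',\zeta'')$ and covariance $\frac s2I$. The means of the column and the row are thus
\[
c_k=\Big(\xi_k-\frac{\zeta_k-i\zeta_k'}4,\ \frac{\zeta_k''}4\Big)^T,
\qquad
r_j=\Big(\xi_j+\frac{\zeta_j+i\zeta_j'}4,\ -\frac{\zeta_j''}4\Big).
\]
Direct multiplication gives
\[
\sum_kiZ_kc_k=(p_2,\ p_0+ip_1)^T,
\qquad
\sum_jir_jZ_j=(p_2,\ p_0-ip_1).
\]
The first of these proves \eqref{eq:first}. On the right of \eqref{eq:second}, the means contribute the product of the two vectors, which is $p_0^2+p_1^2+p_2^2$. The covariance contributes
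\[
-\frac1{8s}\sum_k\tr Z_k^2=-\frac{|\Xi|^2}{4s}.
\]
The total agrees with \eqref{eq:DeltaE}.
\end{proof}

We also need an elementary Littlewood--Paley inequality.

\begin{lem}\label{lem:LP}
Let $F$ be a bounded continuous function from $\R$ to a Hilbert space. For $\operatorname{Im}\zeta>0$ put $\mathcal CF(\zeta)=\frac1{2\pi i}\int F(t)(t-\zeta)^{-2}dt$. Then for all $r>0$,
\[
\int_0^\infty\!\!\int_\R\frac{s\,\|\mathcal CF(t+is)\|^2}{|t+is-ir|}\,dt\,ds\lesssim\int_\R\frac{\|F(t)\|^2}{|t-ir|}\,dt .
\]
\end{lem}

\begin{proof}
By scaling let $r=1$, and write $\zeta=t+is$. On the disc $|\zeta-i|\le\frac12$ we have $\|\mathcal CF\|^2\lesssim\int\|F(u)\|^2\jb u^{-2}du$, and $|\zeta-i|^{-1}$ is integrable there. Outside this disc,
\[
|\zeta-i|^{-1}\lesssim\sum_{j\ge0}2^{-j}\one_{\{|\zeta|\le2^j\}}.
\]
For $\rho=2^j$ we have
\[
\iint_{|\zeta|\le\rho}s\,\|\mathcal CF(\zeta)\|^2\,dt\,ds\lesssim\int\|F(u)\|^2\jb{u/\rho}^{-2}du .
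\]
For the part of $F$ on $|u|\le2\rho$ this follows from Plancherel's theorem. For the other part, the Cauchy--Schwarz inequality gives $\|\mathcal CF\|^2\lesssim\rho^{-1}\int_{|u|>2\rho}\|F(u)\|^2u^{-2}du$. To finish, note that $\sum_{j\ge0}2^{-j}\jb{2^{-j}u}^{-2}\lesssim\jb u^{-1}$.
\end{proof}

\subsubsection{The weighted inequality}

By homogeneity we may assume $\|V\|_d=1$. Let $w$ be as in Lemma~\ref{lem:potential}. Let $\kappa_1(x)$ and $\kappa_2(y)$ be the probability densities on $\R^d$ and $\R^{2d}$ proportional to $\jb x^{-d-1}$ and $\jb y^{-2d-3}$. Define
\[
W_0(x)=\int w(x,y)\kappa_2(y)\,dy,\qquad W=W_0+\kappa_1*W_0 .
\]
By Jensen's inequality and Lemma~\ref{lem:potential}(ii), splitting dyadically in $|y|$,
\[
\int_{B_R}W_0^d\lesssim\sum_{j\ge0}2^{-j}\big(\log(R+2^j)\big)^d\lesssim(\log R)^d.
\]
Minkowski's inequality then gives
\[
\|\kappa_1*W_0\|_{L^d(B_R)}\lesssim\int\kappa_1(x)\log(R+|x|)\,dx\lesssim\log R.
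\]
This proves \eqref{eq:Wsize}.

Fix $0<\eps\le\frac12$, and set
\[
a_0=w^{1-\eps},\qquad a=(\kappa_1\otimes\kappa_2)*a_0 .
\]
By Lemma~\ref{lem:potential}(iii), both functions are bounded, have bounded derivatives and tend to zero at infinity. Both are rotation invariant. By \eqref{eq:chain},
\[
-\cH a_0=(1-\eps)w^{-\eps}(-\cH w)+\eps(1-\eps)w^{-1-\eps}(\cD w)^*\cD w .
\]
Both terms on the right are nonnegative, so $\cH a\le0$. We record three further properties of $a$.

The second term gives $|\cD a_0\,\psi|^2\le\eps^{-1}a_0\inn{-\cH a_0\,\psi}\psi$ for all $\psi\in\mathbb C^{2d}$. By the Cauchy--Schwarz inequality this passes to the convolution:
\begin{equation}\label{eq:gain}
|\cD a\,\psi|^2\le\eps^{-1}a\,\inn{-\cH a\,\psi}{\psi}.
\end{equation}
The first term gives $-\Delta a_0\ge\frac12w^{-\eps}V$ for $|y|\le1$. By Jensen's inequality, $\int_{|y|\le1}w^{-\eps}\kappa_2\,dy\gtrsim W_0^{-\eps}\ge W^{-\eps}$. Hence
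\begin{equation}\label{eq:trace}
-\Delta a(\cdot,0)\gtrsim\kappa_1*(VW^{-\eps}).
\end{equation}
Finally, $\kappa_2$ is comparable to its translates by vectors of length at most one. So
\begin{equation}\label{eq:harnack}
-\cH a(x,0)\lesssim-\cH a(x,y),\qquad|y|\le1 .
\end{equation}

We shall prove that, for $f\in\fB$,
\begin{equation}\label{eq:goal}
\int|Sf|^2VW^{-\eps}dx\lesssim\eps^{-1}\int|f|^2a(x,0)\,dx .
\end{equation}
This implies \eqref{eq:weight}. Indeed, take $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$. For $f\in L^2$ we have $Sf=S\chi(D)f$ and $|\chi(D)f|^2\lesssim\kappa_1*|f|^2$. Since $\kappa_1*\kappa_1\lesssim\kappa_1$, we also have $\kappa_1*a(\cdot,0)\lesssim a(\cdot,0)$, and $a(\cdot,0)\le W^{1-\eps}$ by Jensen's inequality.

Both sides of \eqref{eq:goal} are continuous on $\fB$, so we may assume that $\widehat f$ vanishes near the unit sphere. Let $A$ be the bounded self-adjoint operator on $\fB$ with multiplier $\frac12(1-|\xi|^2)$. Put
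\[
u=Sf,\qquad h=h(s)=e^{-sA}u .
\]
Then $\|h(s)\|_2$ decays exponentially as $s\to\infty$.

Let $Q(s)=Q_{(0,s,0)}(a)$. By rotation invariance, $Q_z(a)=e^{-itA}Q(|\tau|)e^{itA}$. At $z=(0,s,0)$ we therefore have
\begin{equation}\label{eq:P}
\begin{aligned}
(\partial_t+i\partial_{\tau_1})Q_z(a)&=i\,(Q'-[A,Q]),\\
P(s):=-\Delta_zQ_z(a)&=[A,[A,Q]]-Q''-s^{-1}Q'.
\end{aligned}
\end{equation}
By \eqref{eq:second}, $P(s)\ge0$. By Lemma~\ref{lem:identity} and \eqref{eq:Psi},
\begin{equation}\label{eq:qual}
\|Q'(s)\|\lesssim_a1+s^{-1/2},\qquad\|P(s)\|\lesssim_a1+s^{-1}.
\end{equation}
In particular the integrals
\[
I=\int_0^\infty\inn{P(s)h}{h}\,s\,ds,\qquad J=\int_0^\infty\inn{Q(s)Ah}{Ah}\,s\,ds
\]
are finite. The following three steps together give \eqref{eq:goal}.

\medskip
\emph{Step 1: $\int|u|^2VW^{-\eps}\lesssim I$.}
Let $1\le s\le2$. The function $U_sh$ depends on $y''$ only through the factor $e^{-|y''|^2/2s}$. So all components of $\Psi_sh$ are even in $y_k''$, except the second component of the $k$th pair, which equals $-\frac i{2s}y_k''U_sh$. If $\mathbf e_k\in\mathbb C^{2d}$ is the corresponding basis vector, then
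\[
\int_{|y|\le1}y_k''\,\Psi_sh(x,y)\,dy=-\frac i{2s}\,\nu_s(D)u(x)\,\mathbf e_k,
\]
where
\[
\nu_s(\xi)=e^{-s(1-|\xi|^2)/2}(\pi s)^{-d/2}\int_{|y|\le1}(y_1'')^2e^{-(|y'-s\xi|^2+|y''|^2)/2s}dy .
\]
Apply the nonnegative quadratic form $-\cH a(x,0)$ to this vector, and use the Cauchy--Schwarz inequality in $y$ and \eqref{eq:harnack}. Summing over $k$ gives
\[
-\Delta a(x,0)\,|\nu_s(D)u(x)|^2\lesssim\int\inn{-\cH a\,\Psi_sh}{\Psi_sh}\,dy .
\]
The function $\nu_s(\xi)$ is smooth and strictly positive, and $u=(\chi/\nu_s)(D)\,\nu_s(D)u$. Hence $|u|^2\lesssim\kappa_1*|\nu_s(D)u|^2$, uniformly in $1\le s\le2$. By \eqref{eq:trace} and \eqref{eq:second},
\[
\int|u|^2VW^{-\eps}\lesssim\int|\nu_s(D)u|^2\;\kappa_1*(VW^{-\eps})\lesssim\inn{P(s)h}{h}.
\]
Now integrate over $1\le s\le2$.

\medskip
\emph{Step 2: $I\le4\eps^{-1}J$.}
The operator $[A,Q]$ is skew-adjoint, so
\[
\inn{[A,[A,Q]]h}{h}=2\operatorname{Re}\inn{[A,Q]h}{Ah}.
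\]
Using $h'=-Ah$ and \eqref{eq:P}, we obtain
\[
\frac d{ds}\big(s\inn{Q'h}{h}\big)=-s\inn{Ph}{h}-2s\operatorname{Re}\inn{(Q'-[A,Q])h}{Ah}.
\]
By \eqref{eq:qual}, $s\inn{Q'h}{h}$ tends to zero as $s\to0$ and as $s\to\infty$. Thus
\[
I=-2\operatorname{Re}\int_0^\infty\inn{(Q'-[A,Q])h}{Ah}\,s\,ds .
\]
By \eqref{eq:P}, the operator appearing here is, up to the factor $i$, the one computed in \eqref{eq:first}. That identity, \eqref{eq:gain} and \eqref{eq:second} give
\begin{align*}
|\inn{(Q'-[A,Q])h}{Ah}|&\le\int|\cD a\,\Psi_sh|\,|U_sAh|\,dX\\
&\le\eps^{-1/2}\inn{Ph}{h}^{1/2}\inn{QAh}{Ah}^{1/2}.
\end{align*}
Hence $I\le2\eps^{-1/2}I^{1/2}J^{1/2}$, which is the claim.

\medskip
\emph{Step 3: $J\lesssim\int|f|^2a(x,0)\,dx$.}
For $g\in\fB$ consider $q(z)=\inn{Q_z(a)g}{g}$. This function is bounded and nonnegative. Off the axis $\{\tau=0\}$ it is smooth, with
\[
-\Delta q(z)=\|P(|\tau|)^{1/2}e^{itA}g\|_2^2 .
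\]
By \eqref{eq:qual}, $q$ extends continuously to the axis and $\Delta q$ is locally integrable. Moreover the flux of $\nabla q$ through a cylinder of radius $s$ about the axis is $O(s^{1/2})$ per unit length. So the formula for $\Delta q$ holds in the sense of distributions on $\R^3$, and $q$ is superharmonic. By the Riesz decomposition theorem and Liouville's theorem, $q$ is the Newtonian potential of $-\Delta q$ plus a nonnegative constant.

This constant is zero. Indeed $\int_{|y|\le M}|U_sg|^2dX\lesssim(M^2/s)^d\|g\|_2^2$ for every $M$, and $a$ vanishes at infinity, so $q(0,s,0)\to0$ as $s\to\infty$.

As $s\to0$, \eqref{eq:E} shows that the Fourier transform of the measure $|U_sg|^2dX$ converges pointwise to that of $|g|^2dx\otimes\delta_0(dy)$. By L\'evy's continuity theorem, $q(0)=\int|g|^2a(x,0)\,dx$. Since $|(t,\tau)-(0,s,0)|\ge\big|t+is-i|\tau|\big|$, we have shown that
\begin{align}
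\inn{Q(s)g}{g}&\le\frac1{4\pi}\int_{\R^2}\!\int_\R\frac{\|P(|\tau|)^{1/2}e^{itA}g\|_2^2}{\big|t+is-i|\tau|\big|}\,dt\,d\tau,\label{eq:riesz1}\\
\int|g|^2a(x,0)\,dx&=\frac1{4\pi}\int_{\R^2}\!\int_\R\frac{\|P(|\tau|)^{1/2}e^{itA}g\|_2^2}{\big|t-i|\tau|\big|}\,dt\,d\tau.\label{eq:riesz2}
\end{align}

For fixed $\tau\neq0$ let $F_\tau(t)=P(|\tau|)^{1/2}e^{itA}f$. For real $\lambda$ and $\operatorname{Im}\zeta>0$,
\[
\frac1{2\pi i}\int e^{it\lambda}(t-\zeta)^{-2}dt=i\lambda e^{i\zeta\lambda}\one_{\{\lambda>0\}}.
\]
The multiplier of $A$ is positive precisely on the open unit ball. Therefore
\[
\mathcal CF_\tau(t+is)=iP(|\tau|)^{1/2}e^{itA}Ah(s).
\]
Apply \eqref{eq:riesz1} with $g=Ah(s)$, then Lemma~\ref{lem:LP} with $r=|\tau|$, and finally \eqref{eq:riesz2} with $g=f$. This gives
\begin{align*}
J&\lesssim\int_{\R^2}\int_0^\infty\!\!\int_\R\frac{s\,\|\mathcal CF_\tau(t+is)\|_2^2}{\big|t+is-i|\tau|\big|}\,dt\,ds\,d\tau\\
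&\lesssim\int_{\R^2}\!\int_\R\frac{\|F_\tau(t)\|_2^2}{\big|t-i|\tau|\big|}\,dt\,d\tau
=4\pi\int|f|^2a(x,0)\,dx .
\end{align*}
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:weight}. \qed

\section{Concluding remarks}

\subsection{Sharpness of the weighted inequality}
In Theorem~\ref{thm:weight} one cannot replace $\log R$ by $o(\log R)$, nor $1/\eps$ by $o(1/\eps)$. Either change, carried through \S\ref{sec:appl} with $\eps=1/N$, would give $\|h_\delta\|_{M_p}=o(N)$ at $p=\frac{2d}{d-1}$. This contradicts the lower bound in Theorem~\ref{thm:main}.

\subsection{The remaining gap}
We expect that $\lambda_p(N)$ is the true order of $\|h_\delta\|_{M_p}$, but have not proved it. Heuristically, \eqref{eq:riesz2} says that the weight dominates the \emph{sum}, over dyadic lengths, of the averages of $V$ along a wave packet, whereas the supremum of these averages ought to suffice for interior $p$. The sum is of the right size at the endpoints. In the interior it accounts for the extra factor $N^{\sigma}$ in \eqref{eq:interior}.

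\end{document}
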